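\documentclass[12pt]{amsart}
\usepackage[headings]{fullpage}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\HH{\mathbb H}
\def\Qb{\overline{\mathbb Q}}
\def\OK{\mathcal O_K}
\def\M{\mathcal M}
\def\T{\mathcal T}
\def\PSL{\mathrm{PSL}}
\def\PGL{\mathrm{PGL}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator*{\Res}{Res}

\begin{document}

\title{Gluing equations, Mahler measures and Chinburg's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

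\begin{abstract}
Chinburg conjectured in 1984 that for every odd quadratic character $\chi$, a
nonzero rational multiple of $L'(\chi,-1)$ is the Mahler measure of an element
of $\Q(x,y)$. We prove this, and show that the element can be taken to be a
polynomial with rational coefficients. It is read off from an ideal
triangulation of a Bianchi manifold. We also realize, by rational functions
over $\Q$, the derivatives of real Dirichlet $L$-functions at all their
negative trivial zeros, the volumes of all hyperbolic $3$-manifolds divided by
$\pi$, and $L'(E,0)$ for every elliptic curve $E$ over $\Q$. We do not prove
the strong form of the conjecture, which asks for a polynomial with integer
coefficients.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The Mahler measure of a nonzero rational function $R\in\C(x_1,\dots,x_n)$ is
\begin{equation}
m(R)=\int_{[0,1]^n}\log\big|R(e^{2\pi it_1},\dots,e^{2\pi it_n})\big|\,
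dt_1\cdots dt_n .
\end{equation}
Let $-f$ be a negative fundamental discriminant and $\chi_{-f}$ its quadratic
character. Smyth~\cite{Smyth} found that $m(1+x+y)=L'(\chi_{-3},-1)$, and
Chinburg proposed that every $f$ has an identity of this kind.

\begin{conjecture}[{Chinburg~\cite{Chinburg}, see also \cite{Ray,BM,HMR}}]
\label{conj}
For every $f$ there are $R\in\Q(x,y)^*$ and $r\in\Q^*$ with
$m(R)=r\,L'(\chi_{-f},-1)$.
\end{conjecture}

This is often called the weak form of the conjecture. The strong form requires
$R\in\Z[x,y]$. Ray~\cite{Ray} treated $f=3,4,7,8,20,24$. More conductors were
obtained by Boyd and Rodriguez-Villegas~\cite{BRV1,BRV2}, and
Bertin--Mehrabdollahei~\cite{BM} found new solutions in an exact family of
polynomials. Hokken, Mehrabdollahei and Ringeling~\cite{HMR} recently
lengthened the list of examples, and proved the variant of
Conjecture~\ref{conj} in which $R$ may have cyclotomic coefficients. As far as
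we know, both forms were known over $\Q$ for only finitely many $f$.

By Humbert's formula, $\pi L'(\chi_{-f},-1)$ is a rational multiple of the
volume of a hyperbolic $3$-manifold. In~\cite{BRV2} this is exploited through
the $A$-polynomial, which comes from Thurston's gluing equations by
elimination. The difficulty is that solutions other than the geometric one
also contribute to its Mahler measure.

In this paper we prove Conjecture~\ref{conj} without eliminating any variable.
We attach a trinomial to each ideal simplex. Its Mahler measure is given by the
volume of the simplex and an error term. To sum the errors we use the mechanism
behind the symplectic properties of the gluing equations, due to
Neumann--Zagier~\cite{NZ} and Neumann~\cite{Neumann} and developed for
$\PGL(n,\C)$ by Garoufalidis--Zickert~\cite{GZ}: a pairing defined simplex by
simplex is moved to the edges by adjointness. On the edges the error becomes
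the logarithm of an integer, and we divide by that integer. We then combine
this with a descent argument to reach other $L$-values.

\section{Preliminaries and statement of results}

\subsection{Mahler measures}

We regard $\Qb$ as a subfield of $\C$. The Mahler measure takes products to
sums. It does not change if a variable is multiplied by a number of modulus
one, or if $R$ is replaced by the function $\overline R$ with conjugate
coefficients. Jensen's formula says that $m(x-a)=\log^+|a|$.

\begin{definition}
Let $\M_n=\{r\,m(R)\mid r\in\Q,\ R\in\Q(x_1,\dots,x_n)^*\}\subset\R$.
\end{definition}

Each $\M_n$ is a $\Q$-vector space, and $\M_n\subset\M_{n+1}$. A number
$t\neq0$ lies in $\M_n$ if and only if a nonzero rational multiple of $t$ is
the Mahler measure of a single element of $\Q(x_1,\dots,x_n)^*$. So
Conjecture~\ref{conj} states that $L'(\chi_{-f},-1)\in\M_2$.

\subsection{Trinomials and ideal simplices}

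Let $D$ be the Bloch--Wigner dilogarithm. It vanishes on $\R$ and is odd under
complex conjugation. For $z$ in the upper half-plane, $D(z)$ is the volume of
the ideal simplex with vertices $\infty,0,1,z$, whose dihedral angles are the
angles of the triangle $0,1,z$.

\begin{theorem}[{Cassaigne--Maillot~\cite[Prop.~7.3.1]{Maillot}}]
\label{thm:CM}
Suppose that $|a_0|,|a_1|,|a_2|$ are the side lengths of a non-degenerate
triangle with opposite angles $\theta_0,\theta_1,\theta_2$. Let $\Delta$ be the
ideal simplex with these dihedral angles. Then
\begin{equation}
\label{eq:CM}
\pi\,m(a_0+a_1x+a_2y)=\vol(\Delta)+\sum_{j=0}^2\theta_j\log|a_j| .
\end{equation}
\end{theorem}

The right side is a Legendre transform of the volume. In that role it occurs in
the dimer model~\cite{Kenyon} and in discrete conformal geometry~\cite{BPS}.
Other relations between Mahler measures and volumes of polyhedra are studied
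in~\cite{LalinVol}.

\subsection{Symplectic properties of the gluing equations}

For an ideal triangulation $\T$, Neumann~\cite{Neumann} considers maps
\begin{equation}
C_1(\T)\xrightarrow{\ \beta\ }J(\T)\xrightarrow{\ \beta^*\ }C_1(\T).
\end{equation}
Here $C_1(\T)$ is free on the edges of $\T$, and $J(\T)$ is a sum of symplectic
lattices of rank two, one for each simplex. The map $\beta$ records which edges
of simplices are glued together, and $\beta^*$ is its adjoint. One has
$\beta^*\beta=0$. Equivalently, the rows of the gluing matrix $(A\vert B)$ are
symplectically orthogonal; see~\cite[\S2]{GZ}.

We use adjointness in Section~\ref{sec:volume} and orthogonality in
Section~\ref{sec:bloch}. In both places we verify directly what we need.

\subsection{Statement of results}

Let $K=\Q(\sqrt{-f})$. The Bianchi group $\PSL(2,\OK)$ has torsion-free
subgroups of finite index, for instance the principal congruence subgroup of
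level $3$.

\begin{theorem}
\label{thm:main}
Let $d$ be the index of a torsion-free subgroup of finite index in
$\PSL(2,\OK)$. There are a product $P$ of quadratic polynomials in $\Z[x,y]$
and a positive integer $N$ such that
\begin{equation}
m(P/N)=\frac d3\,L'(\chi_{-f},-1).
\end{equation}
Hence Conjecture~\ref{conj} holds for every $f$, with $R$ a polynomial in
$\Q[x,y]$.
\end{theorem}

If non-constant denominators are allowed, the field of coefficients is
irrelevant.

\begin{theorem}
\label{thm:descent}
If $R\in\Qb(x_1,\dots,x_n)^*$, then $m(R)\in\M_n$.
\end{theorem}

For $n=1$, a result of this kind is due to Dubickas~\cite{Dubickas}. We give
three applications. By a \emph{Bloch element} we mean a finite sum
$\xi=\sum_jn_j[z_j]$ with $n_j\in\Q$ and $z_j\in\Qb\setminus\{0,1\}$ such that
\begin{equation}
\label{eq:bloch}
\sum_jn_j\,z_j\wedge(1-z_j)=0\quad\text{in }
\textstyle\bigwedge^2(\Qb^*\otimes\Q).
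\end{equation}
We write $D(\xi)=\sum_jn_jD(z_j)$.

\begin{theorem}
\label{thm:bloch}
For every Bloch element $\xi$ we have $D(\xi)/\pi\in\M_2$.
\end{theorem}

\begin{corollary}
\label{cor:volume}
If $M$ is an oriented hyperbolic $3$-manifold of finite volume, then
$\vol(M)/\pi\in\M_2$. If $F$ is a number field with exactly one complex place,
then $\zeta_F'(-1)\in\M_2$.
\end{corollary}

The second application extends Conjecture~\ref{conj} to all negative integers.

\begin{theorem}
\label{thm:weights}
Let $n\geq1$, and let $\chi$ be a real primitive Dirichlet character, possibly
trivial, with $\chi(-1)=(-1)^n$. Then $L'(\chi,-n)\in\M_{n+1}$.
\end{theorem}

For the third, let $u,v$ be nonzero rational functions on a curve. The form
\begin{equation}
\eta(u,v)=\log|u|\,d\arg v-\log|v|\,d\arg u
\end{equation}
is closed away from the zeros and poles of $u$ and $v$, and it is
bimultiplicative.

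\begin{theorem}
\label{thm:curves}
Let $X$ be a smooth connected projective curve over $\Qb$, let
$u,v\in\Qb(X)^*$, and let $\gamma$ be a loop in $X(\C)$ avoiding their zeros
and poles. Then $\frac1{2\pi}\int_\gamma\eta(u,v)\in\M_2$.
\end{theorem}

\begin{corollary}
\label{cor:elliptic}
For every elliptic curve $E$ over $\Q$ there are $R\in\Q(x,y)^*$ and
$r\in\Q^*$ with $m(R)=r\,L'(E,0)$.
\end{corollary}

\begin{remark}
Deninger~\cite{Deninger} expressed Mahler measures as regulators, and
Theorem~\ref{thm:curves} is a converse for curves. Boyd~\cite{Boyd} found many
identities $m(P)=r\,L'(E,0)$ experimentally. To our knowledge they have been
proved for only finitely many curves; see~\cite{BZ}.
\end{remark}

\subsection{A side comment on integer coefficients}

Theorem~\ref{thm:main} misses the strong form of the conjecture by the constant
$N$, and we do not know how to remove it. In our construction $N=1$ forces
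every simplex to be regular, and this requires $f=3$.

\section{The volume formula}
\label{sec:volume}

Fix a noncompact oriented hyperbolic $3$-manifold $M=\Gamma\backslash\HH^3$ of
finite volume, where $\Gamma\subset\PSL(2,\C)$ is discrete and torsion-free.

\subsection{Decomposition into ideal simplices}

By Epstein--Penner~\cite{EP}, $\HH^3$ has a locally finite $\Gamma$-invariant
tessellation by convex ideal polyhedra. These fall into finitely many orbits,
and their vertices are parabolic fixed points.

An element of $\Gamma$ preserving a polyhedron has finite order, so it is
trivial. The same holds for an element preserving a geodesic between two
parabolic fixed points, because a loxodromic element of a discrete group shares
no fixed point with a parabolic one.

Triangulate one polyhedron from each orbit without adding vertices, and
translate these triangulations by $\Gamma$. We do not require them to agree on
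common faces. Let $\T$ be a set of representatives for the orbits of simplices,
and let $\mathcal E$ be the set of orbits of geodesics that occur as edges of
simplices. Both sets are finite, and
$\vol(M)=\sum_{\Delta\in\T}\vol(\Delta)$.

For $e\in\mathcal E$, let $\Theta_e$ be the sum of the dihedral angles of the
simplices $\Delta\in\T$ at all their edges in the orbit $e$.

\begin{lemma}
\label{lem:angles}
We have $\Theta_e=k_e\pi$ with $k_e\in\{1,2\}$.
\end{lemma}

\begin{proof}
Fix a geodesic $\tilde e$ in the orbit $e$. Since $\Gamma$ acts freely on
simplices and on edges, $\Theta_e$ is the sum of the dihedral angles at
$\tilde e$ of all simplices in $\HH^3$ having $\tilde e$ as an edge. If
$\tilde e$ is an edge of the tessellation, or lies in the interior of a
polyhedron, this sum is $2\pi$. Otherwise $\tilde e$ is a diagonal of a face.
Each of the two adjacent polyhedra then contributes $\pi$ if its triangulation
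uses $\tilde e$, and $0$ if it does not. At least one of them uses it.
\end{proof}

\subsection{The trinomials}

For one parabolic fixed point $p\in\mathbb P^1(\C)$ in each orbit, choose a
vector $v_p\in\C^2$ spanning the line $p$. The stabilizer of $p$ consists of
parabolic elements and the identity, so it fixes $\pm v_p$. Translating by
$\Gamma$ therefore defines $\pm v_p$ for all parabolic fixed points. For an
edge in the orbit $e$ with endpoints $p$ and $q$, the number
\begin{equation}
c_e=\det(v_p,v_q)\neq0
\end{equation}
depends up to sign only on $e$. These are the Ptolemy coordinates
of~\cite{GTZ}. The signs will play no role.

\begin{definition}
For $\Delta\in\T$ with vertices $p_0,\dots,p_3$, put
$c_{ij}=\det(v_{p_i},v_{p_j})$ and
\begin{equation}
P_\Delta=c_{01}c_{23}+c_{02}c_{13}\,x+c_{03}c_{12}\,y .
\end{equation}
\end{definition}

\begin{lemma}
\label{lem:triangle}
The moduli of the coefficients of $P_\Delta$ are the side lengths of a
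non-degenerate triangle. The angle opposite the side $|c_{ij}c_{kl}|$ is the
common dihedral angle of $\Delta$ at the edges $ij$ and $kl$.
\end{lemma}

\begin{proof}
Rescaling one of the four vectors multiplies all three coefficients by the same
number, and acting by $\mathrm{SL}(2,\C)$ does not change them. So we may
assume that $v_{p_0}=(1,0)$ and $v_{p_j}=(z_j,1)$ for $j=1,2,3$. The
coefficients are then $z_2-z_3$, $z_1-z_3$ and $z_1-z_2$. The angle of the
triangle $z_1,z_2,z_3$ at $z_j$ is the dihedral angle of $\Delta$ at the edge
$0j$, and opposite edges of an ideal simplex have equal angles.
\end{proof}

\subsection{Summing the error terms}

Let $\mathcal Q$ be the set of pairs $(\Delta,q)$, where $\Delta\in\T$ and $q$
is a pair of opposite edges of $\Delta$. Give $\R^{\mathcal E}$ and
$\R^{\mathcal Q}$ their standard inner products. Define
\begin{equation}
\beta\colon\R^{\mathcal E}\to\R^{\mathcal Q},\qquad
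\beta(\ell)_{(\Delta,q)}=\ell_e+\ell_{e'},
\end{equation}
where $e$ and $e'$ are the orbits of the two edges in $q$. This is Neumann's
map, before one divides by the relation that the three pairs in a simplex sum
to zero. Let $\theta\in\R^{\mathcal Q}$ be the vector of dihedral angles. By
the definition of $\Theta_e$ and Lemma~\ref{lem:angles}, the adjoint of $\beta$
satisfies
\begin{equation}
\label{eq:adjoint}
(\beta^t\theta)_e=\Theta_e=k_e\pi .
\end{equation}

\begin{proposition}
\label{prop:volume}
We have
\begin{equation}
\sum_{\Delta\in\T}m(P_\Delta)=\frac{\vol(M)}{\pi}
+\sum_{e\in\mathcal E}k_e\log|c_e| .
\end{equation}
\end{proposition}

\begin{proof}
Put $\ell_e=\log|c_e|$. The coordinates of $\beta(\ell)$ are the logarithms of
the moduli of the coefficients of the $P_\Delta$. By
Lemma~\ref{lem:triangle} we may apply~\eqref{eq:CM} to each $P_\Delta$. Summing
gives
\begin{equation}
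\pi\sum_{\Delta\in\T}m(P_\Delta)=\vol(M)+\langle\beta(\ell),\theta\rangle
=\vol(M)+\langle\ell,\beta^t\theta\rangle ,
\end{equation}
and the result follows from~\eqref{eq:adjoint}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Let $\Gamma\subset\PSL(2,\OK)$ be torsion-free of index $d$. Its parabolic
fixed points lie in $\mathbb P^1(K)$, and it preserves $\OK^2$. We may
therefore take all $v_p$ in $\OK^2$, so that all $c_e$ lie in $\OK$. Put
\begin{equation}
P=\prod_{\Delta\in\T}P_\Delta\overline{P_\Delta},\qquad
N=\prod_{e\in\mathcal E}(c_e\overline{c_e})^{k_e}.
\end{equation}
Since $\OK\cap\R=\Z$, each $P_\Delta\overline{P_\Delta}$ lies in $\Z[x,y]$ and
$N$ is a positive integer. Proposition~\ref{prop:volume} gives
$m(P/N)=2\vol(M)/\pi$.

Humbert's formula (see \cite[Ch.~11]{MR}) states that $\PSL(2,\OK)$ has
covolume $f^{3/2}\zeta_K(2)/4\pi^2$. We have
$\zeta_K(2)=\frac{\pi^2}6L(\chi_{-f},2)$, and the functional equation gives
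\begin{equation}
L'(\chi_{-f},-1)=\frac{f^{3/2}}{4\pi}L(\chi_{-f},2).
\end{equation}
Hence $\vol(M)=\frac{\pi d}6L'(\chi_{-f},-1)$, which proves the theorem.\qed

\subsection{An example}

The same cancellation can be seen by hand for $f=7$. Let
$\omega=\frac{1+\sqrt{-7}}2$. A formula recorded in~\cite{Zagier} is equivalent
to
\begin{equation}
2D(\omega)+D\Big(\frac{-1+\sqrt{-7}}4\Big)=\frac\pi2L'(\chi_{-7},-1).
\end{equation}
The two shapes give triangles with sides $(1,\sqrt2,\sqrt2)$ and
$(1,\sqrt2,2)$. With $\alpha=\arccos\frac34$, their error terms
in~\eqref{eq:CM} are $\frac{\pi-\alpha}2\log2$ and $(\alpha+\frac\pi2)\log2$.
Twice the first plus the second is $\frac{3\pi}2\log2$. Multiplying
$1+\omega x+\omega y$ and $1+\omega x+2y$ by their conjugates, we obtain
\begin{equation}
m\Big(\tfrac18\big(1+x+y+2(x+y)^2\big)^2\big((1+2y)^2+x(1+2y)+2x^2\big)\Big)
=L'(\chi_{-7},-1).
\end{equation}

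\section{Descent to rational coefficients}
\label{sec:descent}

Let $F\subset\R$ be a number field. For a polynomial $Q$ over $F$, the product
$\Nm(Q)=\prod_\sigma Q^\sigma$ over all embeddings $\sigma\colon F\to\C$ has
rational coefficients. We shall modify $Q$ so that only the identity embedding
contributes to $m(\Nm(Q))$ in an essential way. Since $F$ is dense in
$F\otimes\R$, we can prescribe the approximate size of an element of $F$ at the
identity and at the other embeddings independently.

\subsection{Logarithms of algebraic numbers}

\begin{lemma}
\label{lem:logs}
If $a\in\Qb^*$, then $\log|a|\in\M_1$.
\end{lemma}

\begin{proof}
Replacing $a$ by $a\bar a$, we may assume that $F=\Q(a)$ is contained in $\R$.
Choose $b\in F$ such that $b$ and $ab$ have modulus greater than $1$, while
$\sigma(b)$ and $\sigma(ab)$ have modulus less than $1$ for all
$\sigma\neq\mathrm{id}$. By Jensen's formula,
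\[
m(\Nm(x-ab))-m(\Nm(x-b))=\log|ab|-\log|b|=\log|a| .\qedhere
\]
\end{proof}

\subsection{Twisting the variables}

For $k\in\Z^n$ and $\alpha\in\C^*$, write
$\alpha^kx=(\alpha^{k_1}x_1,\dots,\alpha^{k_n}x_n)$.

\begin{lemma}
\label{lem:dominant}
Let $P=\sum_\nu a_\nu x^\nu$ be a nonzero complex polynomial. Suppose that
$k\cdot\nu$ attains its maximum over the support of $P$ at a single exponent
$\mu$. Then for all $\alpha$ of sufficiently large modulus,
\begin{equation}
m\big(P(\alpha^kx)\big)=\log|a_\mu|+(k\cdot\mu)\log|\alpha| .
\end{equation}
\end{lemma}

\begin{proof}
Write $P(\alpha^kx)=a_\mu\alpha^{k\cdot\mu}x^\mu(1+S)$. Every monomial $x^\nu$
of the Laurent polynomial $S$ has $k\cdot\nu<0$. For large $|\alpha|$ we have
$|S|<1$ on the unit torus, so the series for $\log(1+S)$ converges uniformly.
No positive power of $S$ has a constant term. Hence $m(1+S)=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:descent}}

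It suffices to treat a polynomial $P$. Since $m(P\overline P)=2m(P)$, we may
assume that its coefficients lie in a number field $F\subset\R$. Choose
$k\in\Z^n$ such that $\nu\mapsto k\cdot\nu$ is injective on the support of $P$.
Choose $C>1$ such that Lemma~\ref{lem:dominant} applies for $|\alpha|>C$ to
every $P^\sigma$, for both $k$ and $-k$.

Now pick $t\in F$ with $|t|<2$ and with $|\sigma(t)|>C+1$ for all
$\sigma\neq\mathrm{id}$. For each $\sigma$, let $\alpha_\sigma$ be a solution
of $\alpha+\alpha^{-1}=\sigma(t)$ with $|\alpha_\sigma|\geq1$. Then
$|\alpha_{\mathrm{id}}|=1$, and $|\alpha_\sigma|>C$ for
$\sigma\neq\mathrm{id}$.

The coefficients of $P(\alpha^kx)P(\alpha^{-k}x)$ are Laurent polynomials in
$\alpha$ invariant under $\alpha\mapsto\alpha^{-1}$. They are therefore
polynomials in $\alpha+\alpha^{-1}$ over $F$. Substituting $t$ for
$\alpha+\alpha^{-1}$ gives $Q\in F[x_1,\dots,x_n]$ with
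\begin{equation}
Q^\sigma(x)=P^\sigma(\alpha_\sigma^kx)\,P^\sigma(\alpha_\sigma^{-k}x).
\end{equation}
For the identity embedding, $m(Q)=2m(P)$. For every other $\sigma$,
Lemmas~\ref{lem:dominant} and~\ref{lem:logs} show that $m(Q^\sigma)\in\M_1$.
Thus
\begin{equation}
2m(P)=m(\Nm(Q))-\sum_{\sigma\neq\mathrm{id}}m(Q^\sigma)\in\M_n ,
\end{equation}
as required.\qed

\section{Bloch elements}
\label{sec:bloch}

Using the principal branch of the argument, put
\begin{equation}
W(z)=\arg(z)\log|1-z|-\arg(1-z)\log|z| .
\end{equation}

\subsection{A single shape}

\begin{lemma}
\label{lem:single}
If $z\in\Qb\setminus\{0,1\}$, then $D(z)+W(z)\in\pi\M_2$.
\end{lemma}

\begin{proof}
Suppose that $z$ lies in the upper half-plane. In the triangle $0,1,z$, the
angle opposite the side $|1-z|$ is $\arg(z)$, and the angle opposite the side
$|z|$ is $-\arg(1-z)$. By~\eqref{eq:CM},
\begin{equation}
D(z)+W(z)=\pi\,m\big(1+zx+(1-z)y\big),
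\end{equation}
so Theorem~\ref{thm:descent} applies. The lower half-plane follows because $D$
and $W$ are odd under conjugation. If $z$ is real, then $D(z)=0$ and both
arguments lie in $\pi\Z$, so Lemma~\ref{lem:logs} applies.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:bloch}}

Let $\xi=\sum_jn_j[z_j]$. By Lemma~\ref{lem:single} it is enough to show that
$\sum_jn_jW(z_j)\in\pi\M_1$. Let $w_1,\dots,w_s$ be a basis, modulo torsion, of
the group generated by the $z_j$ and the $1-z_j$. Up to roots of unity,
\begin{equation}
z_j=\prod_kw_k^{A_{kj}},\qquad 1-z_j=\prod_kw_k^{B_{kj}}
\end{equation}
for integer matrices $A$ and $B$. Condition~\eqref{eq:bloch} says that the rows
of $(A\vert B)$ are orthogonal for the symplectic form with weights $n_j$:
\begin{equation}
\label{eq:orth}
\sum_jn_j(A_{kj}B_{lj}-B_{kj}A_{lj})=0\quad\text{for all }k,l .
\end{equation}
Modulo $\pi\Q$ we have $\arg(z_j)\equiv\sum_kA_{kj}\arg(w_k)$ and
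$\arg(1-z_j)\equiv\sum_kB_{kj}\arg(w_k)$. Hence, modulo the $\Q$-span of the
numbers $\pi\log|w_l|$,
\begin{equation}
\sum_jn_jW(z_j)\equiv\sum_{k,l}\arg(w_k)\log|w_l|
\sum_jn_j(A_{kj}B_{lj}-B_{kj}A_{lj}).
\end{equation}
The right side vanishes by~\eqref{eq:orth}, and Lemma~\ref{lem:logs} completes
the proof.\qed

\subsection{Proof of Corollary~\ref{cor:volume}}

Neumann and Yang~\cite{NY} show that for every oriented hyperbolic $3$-manifold
$M$ of finite volume there is a Bloch element $\xi$ with $D(\xi)=\vol(M)$. This
gives the first statement.

Let $F$ have degree $d$, discriminant $d_F$ and exactly one complex place. By
Borel's volume formula (\cite{Borel}, see also \cite[Ch.~11]{MR}), there is an
arithmetic hyperbolic $3$-manifold whose volume is a nonzero rational multiple
of $|d_F|^{3/2}\zeta_F(2)/\pi^{2d-2}$. By the functional equation,
$\zeta_F'(-1)$ is a rational multiple of $|d_F|^{3/2}\zeta_F(2)/\pi^{2d-1}$. So
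the second statement follows from the first.\qed

\section{Higher weight}

For $l\geq1$ and $b\in\R$, define
\begin{equation}
C_l(b)=\sum_{k\geq1\text{ odd}}\frac{\sin kb}{k^{l+1}}\quad(l\text{ odd}),
\qquad
C_l(b)=\sum_{k\geq1\text{ odd}}\frac{\cos kb}{k^{l+1}}\quad(l\text{ even}).
\end{equation}

\subsection{A family with cyclotomic coefficients}

For $\phi\in\pi\Q$ with $0<\phi<\pi$, put
\begin{equation}
R_{n,\phi}=y-\frac{1-e^{2i\phi}x_1}{1-x_1}\prod_{j=2}^n\frac{1+x_j}{1-x_j},
\qquad a=\frac\pi2-\phi,\qquad b=a-\frac{n\pi}2 .
\end{equation}
The case $\phi=\pi/2$ is due to Lal\'in~\cite{Lalin}.

\begin{proposition}
\label{prop:family}
There are $q_1,\dots,q_n\in\Q$ with $q_n\neq0$ such that
\begin{equation}
m(R_{n,\phi})=\sum_{l=1}^nq_l\,\frac{C_l(b)}{\pi^l}.
\end{equation}
\end{proposition}

\begin{proof}
Let $U=\log|y-R_{n,\phi}|$, viewed as a random variable on the unit torus in
$x_1,\dots,x_n$. By Jensen's formula, $m(R_{n,\phi})$ is the mean of
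$\max(U,0)$.

We first compute the characteristic function of $U$. For $x=e^{2i\theta}$ we
have
\begin{equation}
\Big|\frac{1-e^{2i\phi}x}{1-x}\Big|=|\cos\phi+\sin\phi\cot\theta| .
\end{equation}
If $\theta$ is uniform on $(0,\pi)$, the law of $\cos\phi+\sin\phi\cot\theta$
is the harmonic measure of the upper half-plane at $e^{i\phi}$. For real $s$,
the bounded harmonic function with boundary values $|t|^{is}$ is
\[
\rho e^{i\psi}\longmapsto
\rho^{is}\,\frac{\cosh(s(\pi/2-\psi))}{\cosh(\pi s/2)}.
\]
The factors with $j\geq2$ correspond to $\phi=\pi/2$. By independence, the mean
of $e^{isU}$ is
\begin{equation}
\Phi(s)=\frac{\cosh(as)}{\cosh^n(\pi s/2)} .
\end{equation}
This function is even, so $U$ is symmetric, and $m(R_{n,\phi})$ is half the
mean of $|U|$. From $|u|=\frac1\pi\int_\R(1-\cos us)s^{-2}\,ds$ and Tonelli's
theorem we get
\begin{equation}
m(R_{n,\phi})=\frac1{2\pi}\int_\R\frac{1-\Phi(s)}{s^2}\,ds .
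\end{equation}

The integrand is regular at $0$. Since $|a|<\pi/2$, the function $\Phi$ decays
in horizontal strips, and $|\Phi|\leq1$ on each line $\R+2ji$ with $j\in\Z$.
Moving the contour up through these lines gives
\begin{equation}
\label{eq:residues}
m(R_{n,\phi})=-i\sum_{k\geq1\text{ odd}}\Res_{s=ik}\frac{\Phi(s)}{s^2}.
\end{equation}
For $k$ odd, $\cosh(\pi(ik+h)/2)=i^k\sinh(\pi h/2)$. Therefore
\begin{equation}
\Phi(ik+h)=\frac{e^{ikb}e^{ah}+(-1)^ne^{-ikb}e^{-ah}}{2\sinh^n(\pi h/2)} .
\end{equation}
As $a\in\pi\Q$, the principal part of $e^{ah}/\sinh^n(\pi h/2)$ at $h=0$ has
the form $\sum_{l=1}^nr_l(\pi h)^{-l}$ with $r_l\in\Q$ and $r_n=2^n$. Replacing
$h$ by $-h$ gives the principal part of the second summand. The coefficient of
$h^{l-1}$ in $(ik+h)^{-2}$ is $(-1)^{l-1}l\,(ik)^{-l-1}$, so
\begin{equation}
\Res_{s=ik}\frac{\Phi(s)}{s^2}
=\sum_{l=1}^n\frac{(-1)^{l-1}l\,r_l}{\pi^l(ik)^{l+1}}\cdot
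\frac{e^{ikb}+(-1)^le^{-ikb}}2 .
\end{equation}
The last factor is $i\sin kb$ for odd $l$ and $\cos kb$ for even $l$.
Substituting in~\eqref{eq:residues} gives the result with $q_l=\pm l\,r_l$.
\end{proof}

\begin{corollary}
\label{cor:clausen}
For all $n\geq1$ and $b\in\pi\Q$ we have $C_n(b)/\pi^n\in\M_{n+1}$.
\end{corollary}

\begin{proof}
We use induction on $n$. If $b\equiv(n+1)\pi/2$ modulo $\pi$, then $C_n(b)=0$.
Otherwise, since $C_n(b+\pi)=-C_n(b)$, we may assume that $b$ arises from some
$\phi\in(0,\pi)$ as above. By Theorem~\ref{thm:descent},
$m(R_{n,\phi})\in\M_{n+1}$. The terms with $l<n$ in
Proposition~\ref{prop:family} lie in $\M_{n+1}$ by induction, and $q_n\neq0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:weights}}

Let $f$ be the conductor of $\chi$. The Gauss sum
$\sum_{j=1}^f\chi(j)e^{2\pi ijk/f}$ equals $\chi(k)\sqrt f$ if $\chi$ is even,
and $i\chi(k)\sqrt f$ if $\chi$ is odd. Since $\chi(-1)=(-1)^n$, it follows
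that
\begin{equation}
\sum_{j=1}^f\chi(j)\,C_n(2\pi j/f)
=\sqrt f\,\big(1-\chi(2)2^{-n-1}\big)L(\chi,n+1).
\end{equation}
By Corollary~\ref{cor:clausen}, $\sqrt f\,L(\chi,n+1)/\pi^n\in\M_{n+1}$. The
functional equation
\begin{equation}
L'(\chi,-n)=\pm\frac{n!\,f^{n+1/2}}{2(2\pi)^n}L(\chi,n+1)
\end{equation}
finishes the proof.\qed

\section{Regulators of curves}

Let $X$ be a smooth connected projective curve over $\Qb$. We first treat loops
that lie in a level set $|h|=1$, and then reduce to that case.

\subsection{Level curves}

\begin{lemma}
\label{lem:runge}
Let $C\subsetneq X(\C)$ be a compact annulus or a finite union of disjoint
smooth closed curves. Every function holomorphic near $C$ is a uniform limit on
$C$ of elements of $\Qb(X)$ with no poles on $C$.
\end{lemma}

\begin{proof}
Remove from $X$ one algebraic point in each component of $X(\C)\setminus C$.
The result is an affine curve $Y$ over $\Qb$, and no component of
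$Y(\C)\setminus C$ is relatively compact in $Y(\C)$. By Runge's theorem for
open Riemann surfaces~\cite[\S25]{Forster}, the function is a uniform limit on
$C$ of holomorphic functions on $Y(\C)$. Embed $Y$ as a closed subvariety of an
affine space over $\Qb$. Holomorphic functions on $Y(\C)$ extend to entire
functions, and these are locally uniform limits of polynomials over $\Q(i)$.
\end{proof}

\begin{lemma}
\label{lem:level}
Let $h,v\in\Qb(X)^*$ with $h$ non-constant. Suppose that $C=\{|h|=1\}$ contains
no critical point of $h$ and no zero or pole of $v$. If $\gamma$ is a component
of $C$, then $\frac1{2\pi}\int_\gamma\log|v|\,d\arg h\in\M_2$.
\end{lemma}

\begin{proof}
Orient $C$ so that $\arg h$ increases. For $g\in\Qb(X)^*$ without poles on $C$,
let
\begin{equation}
R_g(x,y)=\prod_{h(p)=x}\big(y-g(p)\big)\in\Qb(x)[y]
\end{equation}
be the characteristic polynomial of $g$ over $\Qb(h)$. Jensen's formula in $y$
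gives
\begin{equation}
m(R_g)=\frac1{2\pi}\int_C\log^+|g|\,d\arg h .
\end{equation}
Choose $\kappa>1$ with $\kappa^{-1}<|v|<\kappa$ on $C$. Apply
Lemma~\ref{lem:runge} to the function equal to $2\kappa$ near $\gamma$ and to
$0$ near $C\setminus\gamma$. We obtain $g$ with $|g|>\kappa$ on $\gamma$ and
$|g|<\kappa^{-1}$ on $C\setminus\gamma$. Then $\log^+|vg|-\log^+|g|$ equals
$\log|v|$ on $\gamma$ and $0$ on $C\setminus\gamma$. So the integral in
question is $m(R_{vg})-m(R_g)$, which lies in $\M_2$ by
Theorem~\ref{thm:descent}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:curves}}

The first homology of the complement of the zeros and poles of $u$ and $v$ is
generated by smooth simple closed curves. Since $\eta(u,v)$ is closed, we may
assume that $\gamma$ is the core of a compact annulus $V$ in this complement.
We may also assume that a holomorphic coordinate $w$, defined near $V$,
identifies $V$ with $\{\rho^{-1}\leq|w|\leq\rho\}$ for some $\rho>1$.

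Call $h\in\Qb(X)^*$ \emph{separating} if it has no zero or pole on $V$, and if
$|h|<1$ on the inner boundary of $V$ and $|h|>1$ on the outer boundary. We
claim that then
\begin{equation}
\label{eq:separating}
\frac1{2\pi}\int_\gamma\eta(h,v)\in\M_2 .
\end{equation}
Choose a rational number $c>0$ so close to $1$ that the two boundary
inequalities hold with $c$ in place of $1$. By avoiding finitely many values,
we can also arrange that $\{|h|=c\}$ contains no critical point of $h$ and no
zero or pole of $v$. Then $\gamma'=V\cap\{|h|=c\}$ is a union of components of
this level set. Together with the inner boundary of $V$, it bounds
$V\cap\{|h|\leq c\}$. With suitable orientations it is thus homologous to
$\gamma$ in $V$, and
\begin{equation}
\frac1{2\pi}\int_\gamma\eta(h,v)
=\frac{\log c}{2\pi}\int_{\gamma'}d\arg v
-\frac1{2\pi}\int_{\gamma'}\log|v|\,d\arg h .
\end{equation}
The first term is an integer multiple of $\log c$. The second lies in $\M_2$ by
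Lemma~\ref{lem:level} applied to $h/c$. This proves~\eqref{eq:separating}.

Approximating $w$ by Lemma~\ref{lem:runge} gives a separating function $h$. For
a sufficiently large integer $j$, the function $uh^j$ is separating as well.
The theorem now follows from~\eqref{eq:separating} and the identity
$\eta(u,v)=\eta(uh^j,v)-j\,\eta(h,v)$.\qed

\subsection{Proof of Corollary~\ref{cor:elliptic}}

Every elliptic curve $E$ over $\Q$ is modular~\cite{BCDT}. Beilinson's theorem
on modular curves~\cite{Beilinson,SS} therefore provides an element of
$K_2(E)\otimes\Q$ whose regulator is a nonzero rational multiple of $L'(E,0)$.
Writing this element as a sum of symbols, we obtain finitely many
$u_j,v_j\in\Q(E)^*$ and a loop $\gamma$ in $E(\C)$, avoiding their zeros and
poles, such that
\begin{equation}
\sum_j\frac1{2\pi}\int_\gamma\eta(u_j,v_j)\in\Q^*\cdot L'(E,0).
\end{equation}
By Theorem~\ref{thm:curves}, the nonzero number $L'(E,0)$ lies in $\M_2$.\qed

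\end{document}
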